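# Maximum Matching in Semi-streaming: Lower Bounds for Few Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semi-streaming algorithm reads the edges of an $n$-vertex graph with $O(n\,\mathrm{polylog}\,n)$ memory. Assadi, Jiang and Xiang recently showed that, in one pass, no such algorithm approximates maximum matching better than the ratio $1/2$ of Greedy. For two passes the best algorithm has ratio $2-\sqrt2\approx0.586$, and only ratios above $8/9$ had been excluded. We prove three lower bounds, all for bipartite graphs.

The main one covers every number $k$ of passes. If the edge order may vary between passes, no deterministic algorithm beats
$$\alpha_k=1-\binom{2k}{k}4^{-k}=\frac12,\ \frac58,\ \frac{11}{16},\ \dots,$$
even if it only estimates the size of the matching. In this setting the optimal two-pass ratio therefore lies between $0.585$ and $0.625$.

The other two hold for randomized algorithms and a fixed order. Among two-pass algorithms whose first pass runs Greedy, the ratio $2-\sqrt2$ is optimal. No two-pass algorithm of any kind beats $5/6$.

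## 1 Introduction

**Streaming.** The semi-streaming model [FKM+05] is meant for graphs whose vertices fit in memory while their edges do not. The edges are read sequentially, and the main cost is the number of passes.

**Matchings.** Greedy keeps an edge whenever both of its endpoints are still free, and so obtains a $1/2$-approximation in one pass. Konrad, Magniez and Mathieu [KMM12] asked whether this can be improved. They showed that it can if the order is random or if a second pass is allowed. Two of these three settings are now understood. In adversarial order one pass cannot beat $1/2$ [AJX26a, AJX26b], and in random order one pass achieves $1-\varepsilon$ [FHM26]. We study the third.

**How much is a second pass, or a $k$-th pass, worth?**

For two passes, the ratio $0.519$ of [KMM12] was raised in [EHM16, KT17] and reached $2-\sqrt2$ in [Kon18]. The same constant was obtained again by other methods [KN21], including a deterministic one [BKSW23] that loses an arbitrarily small $\varepsilon$. The algorithms of [Kon18, KN21, BKSW23] only run Greedy in their first pass, and Konrad and Naidu [KN21] proved that such algorithms cannot beat $2/3$. For unrestricted two-pass algorithms, the strongest bound we know of is $8/9$ [KN24], which followed a conditional bound of Assadi [Ass22].

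**Order of edge arrivals.** We speak of a *fixed order* if all passes read the same sequence. We speak of a *varying order* if each pass may list the edges of the graph differently. Algorithms that compute a greedy solution in each pass, such as those of [BKSW23, ALT21], work in both settings. A lower bound is stronger if it holds for a fixed order.

**Other related work.** A $(1-\varepsilon)$-approximation can be found deterministically in $O(1/\varepsilon^2)$ passes, in bipartite graphs [ALT21] and in general graphs [Ter26, Che26]. The analysis of the algorithm of [ALT21] is tight [KNWW26]. For arbitrary algorithms, $\Omega(\log(1/\varepsilon))$ passes are necessary [AS23, LNNS26]. When the vertices of one side arrive together with their edges, $k$ passes achieve $1-e^{-k}k^k/k!$ [Kap13], which is $0.729$ for $k=2$.

**Our results.** The table lists the ratios that no semi-streaming algorithm can beat by a constant.

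| Passes | Algorithms | Order | Earlier bound | This paper |
|---|---|---|---|---|
| $k$ | deterministic | varying | $1-2^{-O(k)}$ | $1-\binom{2k}{k}4^{-k}$ (**Theorem 1**) |
| 2 | deterministic | varying | $8/9$ | $5/8$ (**Theorem 1**) |
| 2 | randomized, first pass Greedy | fixed | $2/3$ | $2-\sqrt2$, tight (**Theorem 2**) |
| 2 | randomized | fixed | $8/9$ | $5/6$ (**Theorem 3**) |

Since $\binom{2k}{k}4^{-k}\sim1/\sqrt{\pi k}$, a $(1-\varepsilon)$-approximation needs $(1-o(1))/(\pi\varepsilon^2)$ passes in the setting of Theorem 1. This matches the known algorithms up to a constant factor.

We do not determine the optimal ratio of unrestricted two-pass algorithms, and we do not claim that $5/8$ or $5/6$ is tight. The proof of Theorem 1 uses both determinism and the varying order.

**Techniques.** We build on the *blueprints* of [AJX26a, AJX26b], which are constant-size descriptions of hard instances. The use of random walks with random delays also comes from [AJX26b].

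*A blueprint for $k$ passes.* Each vertex follows a random walk. An edge can be hidden at a moment when the walks of its endpoints are at the same level. For $k$ passes this must happen $k$ times, so whole sequences of maxima have to be paired with sequences of minima. We stop the walk at a geometric time in each pass. Its rise and its subsequent fall are then independent and identically distributed, so the two sequences have the same law.

*Deterministic algorithms.* Edges read in the first pass must fit choices that the adversary makes only in later passes. We include edges for every possible future, and we concentrate them on few vertices by giving many players the same list. After each choice, the relevant edges are spread out without changing the computation so far. This iterates the equal-versus-distinct argument of Chakrabarti and Kale [CK16].

*Randomized algorithms.* For Theorem 2 we design a one-pass blueprint around a fixed maximal matching. For Theorem 3 we hide many small one-pass instances in a larger Ruzsa–Szemerédi graph, following the two-level approach of [KN24].

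**Outline.** Section 2 gives definitions and tools, and Section 3 constructs blueprints. Section 4 treats deterministic algorithms, and Section 5 randomized ones.

## 2 Preliminaries

All graphs are simple and bipartite, and $\mu(G)$ is the size of a maximum matching of $G$. Logarithms are binary, and $[t]=\{1,\dots,t\}$.

An algorithm with memory $s$ is in one of at most $2^s$ states between any two edges. Its output depends only on its final state, and its running time is unrestricted. It has *ratio* $\alpha$ if it outputs a matching of $G$ of size at least $\alpha\mu(G)$. A randomized algorithm must do so with probability $2/3$, and its random bits are free. An *estimate* with ratio $\alpha$ is a number in $[\alpha\mu(G),\mu(G)]$.

We use three standard facts [CT06].

- **(F1)** If independent variables are conditioned on an event of probability $p$, the Kullback–Leibler divergences of their new marginals from their old ones sum to at most $\log(1/p)$.
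- **(F2)** For every event $E$, $\mathrm{KL}(\nu'\|\nu)\ge\nu'(E)\log(1/\nu(E))-1$.
- **(F3)** If $Y_1,Y_2,\dots$ and $Z$ are independent and $\Pi$ takes at most $2^s$ values, then $\sum_iI(Y_i;Z,\Pi)\le s$. Moreover, a pair of variables with mutual information $I$ is within total variation distance $\sqrt I$ of the product of its marginals.

The next lemma is a version of the Ruzsa–Szemerédi construction of [FLN+02, GKK12]. We call the indices $j$ *directions*.

**Lemma 1.** Fix $Q\ge2$ and $0<\delta<1$. For every large $t$ there is an abelian group $\Gamma$ with $\log|\Gamma|=O(\log t\log\log t)$, together with maps $\ell_j:\Gamma\to\mathbb Z_Q$, sets $\partial_j\subseteq\Gamma$ and elements $g_{j,a}\in\Gamma$ for $j\in[t]$ and $a\in\mathbb Z_Q$, such that:

1. $\ell_j$ takes all values equally often, and $|\partial_j|\le\delta|\Gamma|$;
2. $\ell_j(x+g_{j,a})=\ell_j(x)+a$ for all $x$;
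3. $\ell_{j'}(x+g_{j,a})=\ell_{j'}(x)$ whenever $j'\ne j$ and $x\notin\partial_{j'}$;
4. the $g_{j,a}$ are nonzero and pairwise distinct.

*Proof.* By Hoeffding's inequality, for some $d=O(\log t)$ with $d\ge4/\delta$ there are $w_1,\dots,w_t\in\{\pm1\}^d$ whose pairwise inner products have absolute value at most $\delta d/(4Q)$.

Let $\Gamma=\mathbb Z_{Qd}^d$ and $\varphi_j(x)=\langle x,w_j\rangle\bmod Qd$. This value is uniform for uniform $x$. Put $\ell_j=\lfloor\varphi_j/d\rfloor$. Put $g_{j,a}=aw_j$, where $a$ is represented in $\{1,\dots,Q\}$. Let $\partial_j$ consist of those $x$ for which $\varphi_j(x)\bmod d$ lies outside $[\delta d/4,\,d-\delta d/4)$.

Adding $g_{j,a}$ changes $\varphi_j$ by $ad$, and every other $\varphi_{j'}$ by at most $\delta d/4$. This gives items 1–3. Item 4 holds because $Q<Qd/2$ and the $w_j$ are distinct. ∎

## 3 Blueprints for Several Passes

### 3.1 Blueprints from Random Walks

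Fix integers $q\ge2$ and $P\ge1$, and let $N=kP$. The *steps* $1,\dots,N$ form $k$ consecutive *periods* of length $P$. There are finitely many left and right *types*. A *node* $u$ consists of a type and a word $u_1\dots u_N\in\mathbb Z_q^N$. We write $u_{<\tau}z$ for the node obtained from $u$ by replacing $u_\tau\dots u_N$ with $z$.

**Definition 1 (Blueprint).** A *$k$-pass blueprint* consists of a set $K$ of nodes, a matching $M$ between left and right nodes, and, for each $e\in M$ and $i\in[k]$, a step $\tau_i(e)$ of period $i$. These $k$ steps are *active* for $e$. We require, for every $e=uv\in M$ and every step $\tau$ active for $e$, that
$$u_{<\tau}z\in K\quad\text{or}\quad v_{<\tau}z\in K\qquad\text{for all }z\in\mathbb Z_q^{N-\tau+1}.\tag{1}$$

We obtain blueprints from the following data.

- A *rule* is a finite list of equally likely moves. A move sends each integer *level* to another level or to "stop". A *run* applies independent moves until it stops, which must happen almost surely. A *trajectory* consists of $k$ runs, each starting at the level where the previous one stopped.
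- A *population* is left or right. It has a mass and a distribution of initial levels, and hence defines a measure on trajectories.
- A set $U$ of levels is given. A left trajectory is *covered* if it ends in $U$. A right trajectory is covered if it ends outside $U$.
- A *marking* sees a whole trajectory and may use randomness. It either declines or selects one move in each run. The $k$ levels just before the selected moves form the *profile*.

**Lemma 2.** Consider finitely many pairs, each consisting of a left and a right population with markings. Suppose that the two populations of each pair induce the same measure on profiles. Let $\sigma$ be the total marked mass on the left, and let $\kappa$ be the total covered mass. Then for every $\varepsilon>0$ there are an integer $\Lambda$ and a $k$-pass blueprint with
$$|M|\ge(\sigma-\varepsilon)\Lambda q^N,\qquad|K|\le(\kappa+\varepsilon)\Lambda q^N.$$
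A population of mass $w$ has $\lceil w\Lambda\rceil$ types, and $M$ joins only paired populations.

*Proof.* Give each type an initial level, so that the distribution within each population converges to the prescribed one as $\Lambda\to\infty$. Let $\omega>0$ be a small rational. Choose $q$ so that a uniform letter encodes a uniform move and an independent start signal of probability $\omega$.

A node reads its word as follows. At the beginning of each period it waits for a start signal. From the next step on it is *running*: it applies the encoded moves until it stops or the period ends. Put a left node in $K$ if its final level is in $U$, and a right node if its final level is not.

Suppose that $u$ and $v$ are both running at the same level just before step $\tau$. Then $u_{<\tau}z$ and $v_{<\tau}z$ end at the same level for every $z$, so (1) holds.

Apply the markings to the nodes all of whose runs stop in time. The *signature* of a marked node consists of its profile and the $k$ steps at which the selected moves occur. Within period $i$, this step has position $W_i+S_i$. Here $S_i$ is the index of the selected move, and the delay $W_i$ is geometric with parameter $\omega$.

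First suppose that periods have unbounded length. The delays are then independent of the marked trajectory. Shifting $W_i$ by $S$ changes its law by at most $\omega S$ in total variation, and the law of $S_i$ does not depend on $\omega$. So, as $\omega\to0$, the measure of signatures is within $o(1)$ of the product of the measure of profiles and the law of $(W_1,\dots,W_k)$. This product is the same for paired populations. For fixed $\omega$, taking $P$ and $\Lambda$ large changes these measures, and the covered mass, arbitrarily little.

Let each node divide at most one unit of weight among signatures, according to its marking probabilities. For each pair of populations and each signature, match the weight on the two sides as far as possible. This gives a fractional matching of size at least $(\sigma-\varepsilon)\Lambda q^N$. Its support is bipartite, so it contains a matching $M$ of at least that size. Each edge of $M$ takes its active steps from a signature shared by its endpoints. ∎

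### 3.2 A Blueprint of Ratio $\alpha_k$

**Lemma 3.** For all $k\ge1$ and $\varepsilon>0$ there is a $k$-pass blueprint with the same number $n_0$ of nodes on each side, $|M|\ge(1-\varepsilon)n_0$ and $|K|\le(\alpha_k+\varepsilon)n_0$.

*Proof.* The rule stops with a small rational probability $\theta$, and otherwise changes the level by $+1$ or $-1$ with equal probability. The *rise* $X$ of a run is its maximum minus its initial level. The *fall* $Y$ is its maximum minus its final level.

We first recall why $X$ and $Y$ are independent and have the same geometric law. This is the classical Wiener–Hopf factorization. Let $\rho=\Pr[X\ge1]$. The Markov property at the first time the run has risen by $a$ gives
$$\Pr[X\ge a]=\rho^a,\qquad\Pr[X=a,\,Y=b]=\rho^a\Pr[X=0,\,Y=b].$$
So $X$ is geometric and independent of $Y$. Reversing and negating the sequence of $\pm1$ moves preserves its probability and exchanges $X$ with $Y$. Finally, $\rho\to1$ as $\theta\to0$, because the simple random walk is recurrent.

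Take one left and one right population, both of mass $1$. A left trajectory starts at $-Y_0$, where $Y_0$ has the same geometric law. We mark the first visit to the maximum of each run. The right population is the mirror image, so it starts at $+Y_0$ and its minima are marked.

Let $X_i,Y_i$ be the rise and fall of run $i$. The left profile is the sequence of partial sums of
$$X_1-Y_0,\quad X_2-Y_1,\quad\dots,\quad X_k-Y_{k-1}.$$
These terms are independent and symmetric. Hence the left and right profiles have the same law, and $\sigma=1$.

Let $U$ be the set of nonnegative levels. A left trajectory ends at
$$F=(X_1+\dots+X_k)-(Y_0+\dots+Y_k),$$
so $\kappa=\Pr[F\ge0]+\Pr[F>0]$.

As $\rho\to1$, the geometric variables multiplied by $1-\rho$ converge to exponential variables. Both probabilities thus tend to the probability that the $(k+1)$-st point of a unit-rate Poisson process precedes the $k$-th point of an independent one. This happens exactly when the first process supplies at least $k+1$ of the first $2k$ points of their union. Therefore
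$$\kappa\to2\Pr[\mathrm{Bin}(2k,\tfrac12)\ge k+1]=1-\binom{2k}{k}4^{-k}.$$
Lemma 2 completes the proof. ∎

## 4 Deterministic Algorithms with $k$ Passes

Fix a $k$-pass blueprint and a small $\delta$ with $1/\delta$ an integer. Let $t$ tend to infinity. Here and in Section 5, the constant in $O(\delta)$ depends only on the blueprint. Other asymptotic notation refers to $t\to\infty$ with $\delta$ fixed.

### 4.1 Construction

**Histories.** Put $T_{N+1}=1$. For $\tau=N,\dots,1$, put
$$t_\tau=t\,T_{\tau+1}^2,\qquad T_\tau=t_\tau T_{\tau+1}.$$
A *history* is a sequence $h\in[t_1]\times\dots\times[t_N]$. Thus $T_\tau$ histories extend any given prefix of length $\tau-1$. Apply Lemma 1 with $Q=q$ and one direction for every nonempty prefix $h_{\le\tau}$.

**Vertices.** Let $b=4T_1/\delta^2$. A vertex is a triple $(\text{type},x,c)$ with $x\in\Gamma^N$ and $c\in\mathbb Z_b$. Its *node under $h$* has the same type and the letters $\ell_{h_{\le\tau}}(x_\tau)$, for $\tau\in[N]$.

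Under any history, each node has exactly $m=b(|\Gamma|/q)^N$ vertices. The number of vertices is $n=\Theta(m)$. Since $T_1=t^{O(1)}$, we have $t=n^{\Omega(1/\log\log n)}$.

**Edges.** For $e=uv\in M$, let $V_{e,h}$ be the set of vertices whose node under $h$ is $u$. For $p\in[b]$, the *$(e,h,p)$-edge* of a vertex $(\text{type}(u),x,c)\in V_{e,h}$ joins it to $(\text{type}(v),x',c+p)$, where
$$x'_\tau=x_\tau+g_{h_{\le\tau},\,v_\tau-u_\tau}\qquad(\tau\in[N]).$$
For fixed $(e,h,p)$, these edges form a perfect matching between the vertices of $u$ and those of $v$ under $h$. An edge determines $p$, it determines $h$ by Lemma 1(4), and it then determines $e$.

**Players.** For $\tau\le N+1$, let $\tau'\ge\tau$ be the first step that is not active for $e$, where $N+1$ counts as not active. Define $r_\tau(e)=\delta m/T_{\tau'}$. We omit $e$ when it is clear. These numbers are integers, $r_\tau$ divides $r_{\tau+1}$, and $r_{N+1}=\delta m$. Also,
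$$r_\tau\ge\delta m/T_{\tau+1}\ \text{ if $\tau$ is active},\qquad T_\tau r_\tau=\delta m\ \text{ otherwise}.\tag{2}$$

Let $R=4m/\delta$. Each $e\in M$ has $R/r_1\le b$ *players*, numbered $p=1,2,\dots$. A player holds a *table*, which gives for every history $h$ a list of $r_1$ entries from $V_{e,h}$. Repetitions are allowed. Player $p$ emits the $(e,h,p)$-edge of each distinct entry of each list, in a fixed order. No edge is emitted twice.

The *block* of $e$ is the output of its players in order. Pass $i$ presents the blocks sorted by $\tau_i(e)$, with ties broken in a fixed way. We say that the block of $e$ is *read at step* $\tau_i(e)$. It remains to choose the tables.

### 4.2 Analysis

Fix a deterministic algorithm with memory $s\le n\sqrt t$. We choose a history $h^*$ one step at a time, and keep many choices of tables open.

Before step $\tau$, the prefix $h^*_{<\tau}$ is known. The $T_\tau$ histories that extend it are *live*. The players of $e$ are grouped into $R/r_\tau$ *teams* of $r_\tau/r_1$ consecutive players. A *team input* is a tuple of tables, one for each player of a team. Its *live part* consists of its $T_\tau r_\tau$ entries for live histories.

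We maintain a nonempty family $\mathcal F_e$ of team inputs with pairwise distinct live parts. Its *deficiency* is
$$\eta_e=\frac{T_\tau r_\tau\log m-\log|\mathcal F_e|}{r_\tau}\ge0.$$
An *admissible assignment* gives every team of every $e$ a member of $\mathcal F_e$. Different teams may receive different members.

**Lemma 4.** The history $h^*$ and the families can be chosen so that the following hold before each step $\tau\le N+1$.

1. All admissible assignments bring the algorithm to the same state after the blocks read at steps before $\tau$.
2. For each $e$ there is a set $Z_e$ of at most $(\tau-1)\delta m$ vertices with this property: if $h$ first differs from $h^*$ at a step before $\tau$ that is not active for $e$, then all entries for $h$ in all members of $\mathcal F_e$ lie in $Z_e$.
3. $\sum_e\eta_e\le(\tau-1)\,|M|\cdot4s/(\delta^3mt)$.

*Proof.* Initially $\mathcal F_e$ contains all tables and $Z_e$ is empty. Step $\tau$ consists of four operations.

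*Reading.* Take the edges $e$ for which $\tau$ is active, in stream order. For each $Y\in\mathcal F_e$, give $Y$ to all teams of $e$. Run the algorithm on the block from its current state, and record the state after each team. Keep only the members that produce the most frequent record.

Every remaining member takes each team from its recorded initial state to its recorded final state. Hence the record is also produced when the teams hold different remaining members. This extends item 1 to the block. There are at most $2^{sR/r_\tau}$ records, so by (2) the deficiency grows by at most
$$\frac{sR}{r_\tau^2}\le\frac{4s\,T_{\tau+1}^2}{\delta^3m}.\tag{3}$$

*Choosing $h^*_\tau$.* A live part splits into $t_\tau$ pieces, one for each possible value $j$ of $h^*_\tau$. Let $\mathcal F_e^j$ be the set of $j$-th pieces that occur in $\mathcal F_e$. Since $|\mathcal F_e|\le\prod_j|\mathcal F^j_e|$,
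$$\sum_{j=1}^{t_\tau}\frac{T_{\tau+1}r_\tau\log m-\log|\mathcal F_e^j|}{r_\tau}\le\eta_e.$$
Sum this over the edges $e$ for which $\tau$ is active, and let $h^*_\tau$ be the value $j$ with the smallest total. For each such $e$, keep one member of $\mathcal F_e$ for each element of $\mathcal F_e^j$.

Measured on the histories that remain live, the total deficiency of these edges has been divided by at least $t_\tau=tT_{\tau+1}^2$. Together with (3), this gives the increment allowed in item 3.

*Freezing.* Suppose $\tau$ is not active for $e$. Classify the members of $\mathcal F_e$ by their entries for the histories that have just ceased to be live. Keep a largest class. There are at most $m^{(T_\tau-T_{\tau+1})r_\tau}$ classes, so the deficiency on the remaining live histories does not increase. The remaining live parts are still distinct. Add the common entries of the class to $Z_e$. By (2) there are at most $\delta m$ of them.

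*Merging.* Let $w=r_{\tau+1}/r_\tau$. Merge the teams of $e$ in consecutive groups of $w$, and replace $\mathcal F_e$ by its Cartesian power $\mathcal F_e^{\,w}$. This changes neither the admissible assignments nor the deficiency, and it preserves item 2. ∎

After step $N$, only $h^*$ is live. Each $e$ has $4/\delta^2$ teams, and each team has $\delta m$ live entries. Since $s=O(m\sqrt t)$, item 3 gives $\eta_e<\delta/2$ for large $t$.

**Lemma 5.** Some admissible assignment gives a graph $G_0$ with $\mu(G_0)\le(|K|+O(\delta))m$.

*Proof.* For each $e$, give all its teams the same member of $\mathcal F_e$. Let $C$ consist of:

- the vertices whose node under $h^*$ is in $K$;
- the vertices with $x_\tau\in\partial_{h^*_{\le\tau}}$ for some $\tau$;
- the sets $Z_e$ and all live entries.

Then $|C|\le(|K|+O(\delta))m$. We show that $C$ is a vertex cover.

Consider an $(e,h,p)$-edge of $G_0$, with $e=uv$, whose left endpoint is outside $C$. This endpoint is not a live entry, so $h\ne h^*$. It is not in $Z_e$, so the first step $\tau$ at which $h$ and $h^*$ differ is active for $e$.

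Now read the letters of both endpoints under $h^*$. Before step $\tau$ the two histories have the same directions, so these letters are those of $u$ and $v$. From step $\tau$ on the directions differ, so by Lemma 1(3) the two endpoints have equal letters. Their nodes under $h^*$ are thus $u_{<\tau}z$ and $v_{<\tau}z$ for some $z$. By (1), the right endpoint is in $C$. ∎

**Lemma 6.** Some admissible assignment gives a graph $G_1$ with $\mu(G_1)\ge(1-\delta)|M|m$.

*Proof.* Fix $e=uv$. Together, its teams hold a sequence of $R$ live entries. Admissible assignments produce $m^R2^{-\eta_eR}$ different sequences. Each position in the sequence belongs to a fixed player $p$, and its entry selects one edge of the perfect matching given by $(e,h^*,p)$.

Call a sequence *bad* if the selected edges contain no matching of size $(1-\delta)m$. By König's theorem, these edges are then covered by at most $(1-\delta)m$ of the $2m$ vertices of $u$ and $v$. There are at most $4^m$ such covers, and each leaves at most $(1-\delta)m$ choices per position. As $\delta R=4m$, the number of bad sequences is at most
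$$4^m(1-\delta)^Rm^R\le m^R2^{-\delta R/2}.$$
Since $\eta_e<\delta/2$, some admissible sequence is not bad. Choose one for every $e$. The resulting matchings are vertex-disjoint, because $M$ is a matching. ∎

**Theorem 1.** Fix $k\ge1$ and $\varepsilon>0$. If the order may vary between passes, no deterministic $k$-pass algorithm with memory $n^{1+o(1/\log\log n)}$ has ratio
$$1-\binom{2k}{k}4^{-k}+\varepsilon$$
on bipartite graphs. The same holds for estimating $\mu(G)$.

*Proof.* Such an algorithm has $s\le n\sqrt t$ for large $t$. By Lemma 4(1), it gives the same output on $G_0$ and $G_1$. Correctness on $G_0$ bounds the size of the output, or the estimate, by $\mu(G_0)$. So its ratio on $G_1$ is at most
$$\frac{|K|+O(\delta)}{(1-\delta)|M|}.$$
With the blueprint of Lemma 3 and small $\delta$, this is less than $\alpha_k+\varepsilon$. ∎

## 5 Randomized Two-pass Algorithms on a Fixed Order

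### 5.1 A Random Graph for One-pass Blueprints

Both remaining theorems use a random graph built from a one-pass blueprint. It plays the same role as the instances of [AJX26a]. We give a direct construction because we need its internal structure.

Apply Lemma 1 with $t$ directions and $Q=q^N$. Identify the values of $\ell_j$ with $\mathbb Z_q^N$ by any bijection. For $d\in\mathbb Z_q^N$, let $\pi_{j,d}(y)=y+g_{j,a}$, where $a$ is chosen so that $\ell_j(\pi_{j,d}(y))=\ell_j(y)+d$ in $\mathbb Z_q^N$. This map translates each class of $\ell_j$ onto a class, and it is a permutation of $\Gamma$.

The vertices are the pairs $(\text{type},x)$ with $x\in\Gamma^N$. Draw independent uniform *secrets* $J_1,\dots,J_N\in[t]$. The node of a vertex has its type and the word $z(x)$, defined by
$$z_i(x)=\sum_{\tau\le i}\big(\ell_{J_\tau}(x_\tau)\big)_i .$$
The prefix $z_{<\tau}(x)$ depends only on the secrets $J_{<\tau}$. Every node has $m=(|\Gamma|/q)^N$ vertices.

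We define a set $S_{\tau,j}$ of vertex pairs for each step $\tau$ and direction $j$. Take every $e=uv\in M$ with active step $\tau$, and every $x$ with $z_{<\tau}(x)=u_{<\tau}$. Include the pair formed by $(\text{type}(u),x)$ and $(\text{type}(v),x')$, where:

- for $i<\tau$, $x'_i=\pi_{J_i,d}(x_i)$, with $d$ equal to $v-u$ in position $i$ and zero elsewhere;
- $x'_\tau=\pi_{j,d}(x_\tau)$, with $d$ equal to $v-u$ in positions $\tau,\dots,N$ and zero elsewhere;
- for $i>\tau$, $x'_i=x_i$.

The *gadget* contains each pair of each $S_{\tau,j}$ independently with probability $1-\delta$. Its edges in $\bigcup_jS_{\tau,j}$ form *part* $\tau$. The pairs in the sets $S_{\tau,J_\tau}$ are *special*.

**Lemma 7.**

1. The sets $S_{\tau,j}$ are pairwise disjoint, and $S_{\tau,j}$ is determined by $J_{<\tau}$.
2. The special pairs contain a matching of size $|M|m$.
3. Some set $C$ of at most $(|K|+O(\delta))m$ vertices, including all vertices with node in $K$, covers every edge that is not special.

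*Proof.* The last nonzero coordinate of $x'-x$ identifies $\tau$, and by Lemma 1(4) its value identifies $j$. This proves disjointness. The rest of item 1 is immediate from the definition.

For $j=J_\tau$, the map $x\mapsto x'$ is injective and $z(x')=z(x)+v-u$. So it matches the vertices of $u$ to those of $v$, which proves item 2.

Let $C$ contain the vertices with node in $K$ and those with $x_\tau\in\partial_{J_\tau}$ for some $\tau$. If $j\ne J_\tau$ and $x_\tau\notin\partial_{J_\tau}$, then $z(x')=v_{<\tau}z_{\ge\tau}(x)$. Item 3 now follows from (1). ∎

The next lemma limits what a few memory states reveal about one part.

**Lemma 8.** Let $X$ contain each element of some disjoint sets $S_1,S_2,\dots$ independently with probability $1-\delta$. Let $\mathcal R$ be an event of probability at least $2^{-4s}$, and let $m\ge\delta^{-3}$. Call $S_i$ *exposed* if some $F\subseteq S_i$ with $|F|\ge\delta m$ satisfies $\Pr[F\subseteq X\mid\mathcal R]>2\delta$. Then at most $4s/(\delta^3m)$ sets are exposed.

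*Proof.* Without conditioning, $\Pr[F\subseteq X]\le2^{-\delta^2m}$. By (F2), the conditional law of $X\cap S_i$ for an exposed set has divergence at least $2\delta^3m-1\ge\delta^3m$. By (F1), the divergences sum to at most $4s$. ∎

### 5.2 Algorithms Whose First Pass Is Greedy

As in [KN21], we consider algorithms that retain only the Greedy matching from the first pass. The second pass is unrestricted.

**Lemma 9.** For every $\varepsilon>0$ there is a one-pass blueprint with $|K|\le(2-\sqrt2+\varepsilon)|M|$ in which some types are designated *central*, such that:

1. every edge of $M$ has an endpoint of central type;
2. the central types come in left–right pairs, and for each pair and each word, one of the two corresponding nodes is in $K$.

*Proof.* Let $a$ be a large integer. The rule is the simple random walk on $\{0,\dots,2a\}$, stopped at $0$ and at $2a$. Let $U=\{2a\}$.

There are two central populations, one on each side. Both have mass $1$ and start at level $a$. There are also two outer populations of mass $w=(3-2\sqrt2)a+1$. The left one starts at $1$ and the right one at $2a-1$. By the gambler's ruin formula, the covered mass is
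$$\kappa=1+w/a=4-2\sqrt2+1/a.$$

Pair the central right population with the outer left one. For a central right trajectory, let $Y$ be the larger of $1$ and its minimum, and mark its first visit to $Y$. We claim that
$$\Pr[Y\ge y]\le w/y\qquad(1\le y\le a).\tag{4}$$
This is clear for $y=1$. For $y\ge2$, put $h=(y-1)/(2a)$. Gambler's ruin gives $\Pr[Y\ge y]=(\frac12-h)/(1-h)$. Moreover,
$$\frac{h(\frac12-h)}{1-h}=\frac32-(1-h)-\frac1{2(1-h)}\le\frac32-\sqrt2 .$$
Since $y=2ah+1$, inequality (4) follows.

The right side of (4) is the mass of outer left trajectories that reach level $y$. We can therefore assign levels to a mass $1$ of these trajectories, so that the assigned level has the law of $Y$ and never exceeds the maximum of the trajectory. Mark the first visit to the assigned level. The two populations now have the same measure of profiles.

Treat the central left and outer right populations symmetrically. Then $\sigma=2$, and Lemma 2 gives the ratio and item 1.

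The two central populations have equally many types, all with initial level $a$. Pair these types arbitrarily. In the blueprint of Lemma 2, two such nodes with the same word end at the same level, so one of them is in $K$. ∎

**Theorem 2.** Fix $\varepsilon>0$. No randomized two-pass algorithm with memory $n^{1+o(1/\log\log n)}$ whose first pass is Greedy has ratio $2-\sqrt2+\varepsilon$ on bipartite graphs, even for a fixed order.

*Proof.* Build the gadget for the blueprint of Lemma 9. It has $n=\Theta(m)$ vertices, and $t=n^{\Omega(1/\log\log n)}$. We may thus take $s=\lfloor n\sqrt t\rfloor$.

For each pair of central types and each $x\in\Gamma^N$, add an edge between the two vertices with coordinate $x$. These edges form a matching $M_0$ that does not depend on the secrets. By Lemma 9(2), the set $C$ covers $M_0$.

The stream presents $M_0$ and then parts $1,\dots,N$. By Lemma 9(1), Greedy returns exactly $M_0$, so the first pass gives no information. Fix the random bits of the algorithm so that it succeeds with probability $2/3$ on this distribution. Let $F$ be its output.

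Fix $\tau$, and condition on $J_{<\tau}$ and the earlier parts. Let $X$ be part $\tau$, and let $\Pi$ be the state after the second pass has read it. Let $\mathcal R$ be the set of values of $X$ that lead to $\Pi$. There are at most $2^s$ states, so $\Pr[\mathcal R]\ge2^{-4s}$ except with probability $o(1)$.

The secret $J_\tau$ is independent of $\Pi$. By Lemma 8, $S_{\tau,J_\tau}$ is therefore exposed with probability at most $4s/(\delta^3mt)+o(1)=o(1)$. Condition further on $\Pi$, on all secrets and on the later parts. This determines $F$, while $X$ has its original law conditioned on $\mathcal R$. Hence
$$\Pr\big[F\subseteq E(G)\text{ and }|F\cap S_{\tau,J_\tau}|\ge\delta m\big]\le2\delta+o(1).$$

Sum over $\tau$ and use Lemma 7(3). With probability $1-O(\delta)$, the output is invalid or has size at most $(|K|+O(\delta))m$. By Lemma 7(2) and the Chernoff bound, $\mu(G)\ge(1-2\delta)|M|m$ with probability $1-o(1)$. So the ratio is at most $|K|/|M|+O(\delta)$, and the theorem follows from Lemma 9. ∎

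### 5.3 Arbitrary Two-pass Algorithms

#### Construction

Take the gadget for the blueprint of Lemma 3 with $k=1$ and a small parameter $\varepsilon'$. It has $b=\Theta(m)$ vertices on each side, where
$$|M|m\ge(1-\varepsilon')b,\qquad|K|m\le(\tfrac12+\varepsilon')b.$$

Apply Lemma 1 a second time, with $Q=2$ and $t_0=tb$ directions. Denote the resulting objects by $\Gamma^0,\ell^0_j,\partial_j^0,g^0_{j,a}$, and put $H=|\Gamma^0|/2$. For each $\xi\in\Gamma^0$, create a left cluster $A_\xi$ and a right cluster $B_\xi$, each with $b$ vertices.

For every $j\in[t_0]$ and every $\xi$ with $\ell^0_j(\xi)=0$, place an independent copy of the gadget between $A_\xi$ and $B_{\xi+g^0_{j,1}}$. Each copy has its own secrets. There are $H$ copies for each direction, and different copies use different pairs of clusters.

Draw $J_0\in[t_0]$ uniformly and independently. The copies of direction $J_0$ are *selected*. A cluster $A_\xi$ is *closed* if $\ell^0_{J_0}(\xi)=1$, and a cluster $B_\xi$ is closed if $\ell^0_{J_0}(\xi)=0$. Match the $2Hb$ vertices of closed clusters to new vertices. The graph $G$ has $n=6Hb$ vertices, and $t=n^{\Omega(1/(\log\log n)^2)}$.

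The stream consists of $N$ *segments* followed by this last matching. Segment $\tau$ contains part $\tau$ of every copy.

#### Analysis

Fix a deterministic two-pass algorithm with memory $s=\lfloor n\sqrt t\rfloor$, and let $F$ be its output. If $F$ is a matching of $G$, let $\Phi$ be its number of special edges of selected copies. Otherwise let $\Phi=0$.

**Lemma 10.** $\mathbb E\,\Phi\le(O(\delta)+o(1))Hb$.

*Proof.* Fix $\tau$. Condition on all secrets and parts with index less than $\tau$, in all copies. Let $X$ be segment $\tau$. Let $Y_i$ be the $\tau$-th secret of copy $i$, and write $S_{i,y}$ for the set $S_{\tau,y}$ of that copy. Let $Z$ consist of all $Y_i$ and all later secrets and parts. Then $X$, $Z$ and $J_0$ are independent. Consider four states of the algorithm.

- $\Pi_1$ is the state after segment $\tau$ in the first pass. It is a function of $X$.
- $\Pi_2$ is the state after segment $N$ in the first pass. It is a function of $(\Pi_1,Z)$.
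- $\Pi_3$ is the state before segment $\tau$ in the second pass. It is a function of $(\Pi_2,J_0)$.
- $\Pi_4$ is the state after segment $\tau$ in the second pass. It is a function of $(\Pi_3,X)$.

Let $\mathcal R$ be the set of values of $X$ that lead to $\Pi_1$ in the first pass and from $\Pi_3$ to $\Pi_4$ in the second. Given $(Z,J_0,\Pi_1,\Pi_4)$, the output $F$ is determined, and $X$ has its original law conditioned on $\mathcal R$.

There are at most $2^{3s}$ possible sets $\mathcal R$, and $X$ belongs to the one that occurs. So $\Pr[\mathcal R]\ge2^{-4s}$ except with probability $2^{-s}$. When this bound holds, let $\mathcal E$ be the set of pairs $(i,y)$ for which $S_{i,y}$ is exposed. Otherwise let $\mathcal E$ be empty. By Lemma 8, $|\mathcal E|\le4s/(\delta^3m)$.

The set $\mathcal E$ is a function of $(X,\Pi_2,J_0)$. Write $\mathcal E_j$ for its value when $J_0$ is set to $j$. Then $\mathcal E_j$ is a function of $(X,\Pi_2)$. By (F3), every copy $i$ of direction $j$ satisfies
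$$\Pr[(i,Y_i)\in\mathcal E_j]\le\frac{\mathbb E\,|\{y:(i,y)\in\mathcal E_j\}|}{t}+\sqrt{I(Y_i;X,\Pi_2)}.$$

Average over all $t_0H$ copies, using (F3) again and the concavity of the square root. Since $J_0$ is independent of $(X,Z)$, a uniformly random selected copy $i$ has $(i,Y_i)\in\mathcal E$ with probability at most
$$\frac{4s}{\delta^3mHt}+\sqrt{\frac{s}{t_0H}}=O(t^{-1/4}).$$

When $S_{i,Y_i}$ is not exposed, the conditional probability that $F$ is valid and contains at least $\delta m$ pairs of $S_{i,Y_i}$ is at most $2\delta$. A matching contains at most $b$ such pairs. So step $\tau$ contributes at most $H(\delta m+(2\delta+o(1))b)$ to $\mathbb E\,\Phi$. Summing over $\tau$ proves the lemma. ∎

**Theorem 3.** Fix $\varepsilon>0$. No randomized two-pass algorithm with memory $n^{1+o(1/(\log\log n)^2)}$ has ratio $5/6+\varepsilon$ on bipartite graphs, even for a fixed order.

*Proof.* Fix the random bits so that the algorithm succeeds with probability $2/3$ on the distribution above.

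The selected copies are vertex-disjoint and avoid the closed clusters. By Lemma 7(2) and the Chernoff bound, with probability $1-o(1)$,
$$\mu(G)\ge2Hb+(1-2\delta)(1-\varepsilon')Hb.$$

Consider a copy that is not selected, with left cluster $A_\xi$. If $\xi\notin\partial^0_{J_0}$, its two clusters have the same value of $\ell^0_{J_0}$, so one of them is closed. Thus the following vertices cover all edges except the special edges of selected copies:

- the closed clusters;
- the clusters $A_\xi$ with $\xi\in\partial^0_{J_0}$;
- the sets $C$ of the selected copies.

A valid output therefore satisfies
$$|F|\le\big(\tfrac52+\varepsilon'+O(\delta)\big)Hb+\Phi.$$
By Lemma 10 and Markov's inequality, $\Phi\le\sqrt\delta\,Hb$ with probability $1-O(\sqrt\delta)$. Choosing first $\varepsilon'$ and then $\delta$ small makes the ratio less than $5/6+\varepsilon$. ∎
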